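\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calK}{{\mathcal K}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title{Genus-free Chabauty bounds for symmetric powers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a curve of genus $g\ge2$ over a number field $K$, whose Jacobian has Mordell--Weil rank $r$. Park's theorem bounds the number of rational points of $\Sym^dX$ outside the special set in terms of $d$, $g$ and a prime of good reduction, when $r\le g-d$ and an analytic assumption holds. We show, with neither hypothesis, that the number of these points in a residue disk is bounded in terms of $d$, $r$ and $[K:\Q]$ alone, independently of the genus and of the prime. For arbitrary reduction we show that their total number is at most $cg^d+Cg^{d-1}$, where $c$ depends only on $d$ and $[K:\Q]$, and $C$ depends also on $r$. The main tool is a $p$-adic inequality of Castelnuovo--Severi type for logarithmic differentials.
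\end{abstract}
\maketitle

\section{Introduction}

In what follows, $X$ is a \textbf{nice} (smooth, projective, geometrically integral) curve of genus $g\ge2$ over a number field $K$, with Jacobian $J$, and $r$ is the rank of $J(K)$. We fix $d\ge1$ and identify $(\Sym^dX)(K)$ with the set of effective $K$-rational divisors of degree $d$. If $X$ has good reduction at a prime $\mathfrak p\mid p$ with residue field $\F_q$, we put
\[
N_j:=\#(\Sym^jX)(\F_q),\qquad N_0:=1.
\]
For $K=\Q$ and $r<g$, Coleman \cite{Col} proved that $\#X(\Q)\le N_1+2g-2$ if $p>2g$. Stoll \cite{Sto06} removed the genus from this estimate: $\#X(\Q)\le N_1+2r$ if $p>2r+2$. Our goal is a genus-free bound for $\Sym^dX$. This variety can have infinitely many rational points, so some of them must be excluded.

\begin{defn}
The \textbf{special set} of $\Sym^dX$ is the Zariski closure of the union of the images of all nonconstant rational maps from group varieties to $\Sym^dX$ over $\overline K$. A point outside it is \textbf{nonspecial}.

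The \textbf{Chabauty locus} at $\mathfrak p$ of $E\in(\Sym^dX)(K)$ is the set of $E'\in(\Sym^dX)(\C_p)$ with $\int_E^{E'}\omega=0$ for every regular differential $\omega$ annihilating $J(K)$. It does not depend on $E$. We call $E$ \textbf{$\mathfrak p$-isolated} if it is an isolated point of this locus.
\end{defn}

Our starting point is the following statement.

\begin{theorem}[Park \cite{Par}]\label{T:Park}
Let $K=\Q$ and $r\le g-d$, and let $X$ have a rational point and good reduction at $p$. Assume that all positive-dimensional components of the zero locus of $d$ chosen annihilating integrals lie in the special set. Then the number of nonspecial points of $(\Sym^dX)(\Q)$ is at most an effectively computable number $N(p,d,g)$.
\end{theorem}

We remove the assumption, the rank condition and the condition of good reduction. At a good prime we also remove the genus from the bound.

\begin{theorem}\label{T:main}
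There are an effectively computable constant $c=c(d,[K:\Q])$ and a constant $C=C(d,r,[K:\Q])$ such that the following holds for every $X$.
\begin{itemize}
\item[(a)] The number of nonspecial points of $(\Sym^dX)(K)$ is at most
\[
c\,g^d+C\,g^{d-1}.
\]
\item[(b)] If $X$ has good reduction at $\mathfrak p$, then each residue disk of $\Sym^dX$ contains at most $C$ of these points, and their total number is at most
\[
N_d+C\,(N_0+\dots+N_{d-1}).
\]
\end{itemize}
\end{theorem}

The only ingredient of $C$ that we do not make effective is the uniform Mordell--Lang theorem, applied to one quotient of $X$ of bounded genus. It can be avoided in the following cases.

\begin{theorem}\label{T:eff}
There are effectively computable $c_1=c_1(d,[K:\Q])$ and $C_1=C_1(d,r,[K:\Q])$ with the following properties.
\begin{itemize}
\item[(a)] If $X$ has good reduction at $\mathfrak p$, each residue disk of $\Sym^dX$ contains at most $\min\{C_1,(2g)^{c_1}\}$ nonspecial $\mathfrak p$-isolated $K$-points.
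\item[(b)] If $X$ has no nonconstant morphism to a curve of genus between $2$ and $C_1$, one can take $C=C_1$ in Theorem \ref{T:main}.
\item[(c)] If $X$ has $K$-gonality greater than $C_1$, a $K$-point, and good reduction at $\mathfrak p$, then
\[
\#(\Sym^dX)(K)\le\sum_{j=0}^d\binom{r+j}{j}N_{d-j}.
\]
\end{itemize}
\end{theorem}

Under the assumption of Theorem \ref{T:Park}, every nonspecial rational point is $p$-isolated. Since $N_d\le(q+2g\sqrt q+1)^d$, part (a) contains Theorem \ref{T:Park}. Gunther and Morrow \cite{GM} observed that the argument of \cite{Par} needs a further transversality hypothesis; we use neither that argument nor that hypothesis. In particular, the following statement, which is conditional in \cite{GM}, holds unconditionally.

\begin{cor}\label{C:hyp}
For each $d>1$ there is a number $B_d$ with the following property. For every $g>d$, a positive proportion of the genus $g$ hyperelliptic curves over $\Q$ with a marked rational Weierstrass point, ordered by height, have at most $B_d$ points of degree $d$ that are not pulled back from points of degree $d/2$ on $\PP^1$.
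\end{cor}

For $d=2$ and $g\ge4$, Laga and Swaminathan \cite{LS} proved this with no such points at all.

Several other bounds are known. Gao, Ge and K\"uhne proved the following.

\begin{theorem}[{\cite[Theorem 1.1$'$]{GGK}}]\label{T:GGK}
Let $Z$ be an irreducible subvariety of a polarized abelian variety $A$ in characteristic $0$, and let $\Gamma$ be a subgroup of rank $r$. At most $c(\dim A,\deg Z)^{r+1}$ points of $Z\cap\Gamma$ lie on no positive-dimensional coset contained in $Z$.
\end{theorem}

This bounds the number of nonspecial points by $c(g,d)^{r+1}$, with no control of the dependence on $g$. For $d=1$, Katz, Rabinoff and Zureick-Brown \cite{KRZB}, following Stoll \cite{Sto19}, obtain $O(g^2)$ when $r\le g-3$, and Yu, Yuan and Zhou \cite{YYZ} obtain $10^{13}g^8(1+3\log g/g)^r$ in all ranks. For $d=2$ and $r\le g-4$, Vemulapalli and Wang \cite{VW} obtain $O(g^4)$ under Park's assumption and the transversality hypothesis. Caro and Pasten \cite{CP} prove a bound of Coleman's shape for $d=2$ and $r\le1$, for $p$ large in terms of $g$ and under conditions on the reduction. Our gain is in the dependence on $g$ and $p$. Our dependence on $r$ is much worse than in \cite{YYZ}, and we have not tried to optimize it.

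The proof has two parts. If many rational divisors are $p$-adically close to each other, the rank of $J(K)$ forces relations among them. These give rational functions with few zeros and poles, lying in a few disks and annuli. The multiplicities are not controlled, so the functions can have huge degree. The first part shows that the ratio of the logarithmic differentials of two such functions nevertheless has degree bounded independently of $g$. All short relations therefore come from a single quotient of $X$ of bounded genus. The second part is a combinatorial argument that separates the divisors containing a fibre of this quotient map from the others. Treating fibres of a covering separately goes back to Siksek's relative Chabauty method \cite{Sik}.

In \S\ref{S:padic} we collect some facts on Laurent series. The bound for logarithmic differentials is proved in \S\ref{S:log}. In \S\ref{S:Chab} we count $\mathfrak p$-isolated points in terms of the genus, which is needed only for Theorem \ref{T:eff}(a). Theorems \ref{T:main} and \ref{T:eff} are proved in \S\ref{S:count}, and Corollary \ref{C:hyp} in \S\ref{S:app}.

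\section{$p$-adic geometry}\label{S:padic}

We work with Berkovich curves over $\C_p$, with $v(p)=1$. Thus $v(m)\le\log_2|m|$ for nonzero $m\in\Z$, whatever $p$ is.

\subsection{Points of type 3}
For irrational $s$, the series $G=\sum_{k\in\Z}a_kt^k$ with $v(a_k)+ks\to\infty$ form a complete field, with $v(G)=\min_k(v(a_k)+ks)$. For $G\neq0$ the minimum is attained at a unique index, the \textbf{order} $\ord G$. It is determined by $v(G)$ modulo $\Q$.

A point $x$ of type 3 on a smooth curve lies on the skeleton of an annulus, so its completed residue field $\calH(x)$ is such a field. So is any extension of finite degree $a$, and in a suitable coordinate, passing to it multiplies orders by $a$. We use the following standard facts; see \cite[\S3.6]{Ber} and \cite{BPR}.
\begin{itemize}
\item[(P1)] On a compact curve whose boundary points are of type 3, the number of zeros minus the number of poles of a meromorphic function is minus the sum of its orders at the boundary points. Coordinates are oriented so that $v(t)$ increases on leaving the curve.
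\item[(P2)] A meromorphic function of order $m\ne0$ at a point of type 3 restricts, on a thin annulus on either side of the point, to a map of degree $|m|$ onto an annulus.
\end{itemize}
Termwise differentiation gives $v(G)\le v(t\,dG/dt)\le v(G)+v(\ord G)$. Hence, for every element $\xi$ of nonzero order,
\begin{equation}\label{E:der}
v(G)-v(\ord\xi)\le v(\xi\,dG/d\xi)\le v(G)+v(\ord G).
\end{equation}

\begin{lemma}\label{L:second}
If $\ord\xi=b\ne0$ and $\ord\delta=\mu\notin\{0,b\}$, then
\[
v(\xi^2\,d^2\delta/d\xi^2)\le v(\delta)+v\bigl(b\mu(\mu-b)\bigr).
\]
\end{lemma}
\begin{proof}
Put $G=d\delta/d\xi$ and $H=\delta-\xi G$. Then $\xi^2d^2\delta/d\xi^2=\xi^2dG/d\xi=-\xi\,dH/d\xi$. By \eqref{E:der}, its valuation is at most $v(\xi G)+v(\ord G)$ and at most $v(H)+v(\ord H)$. If $v(\xi G)<v(H)$, then $v(\xi G)=v(\delta)$ and $\ord G=\mu-b$. If $v(H)<v(\xi G)$, then $v(H)=v(\delta)$ and $\ord H=\mu$. Otherwise both valuations are at most $v(\delta)$ and $\ord H-\ord G=b$, so one of the two orders has valuation at most $v(b)$.
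\end{proof}

The next lemma is a form of the $p$-adic Rolle theorem used in \cite{Col,Sto06,KRZB}.

\begin{lemma}\label{L:Rolle}
Let $u=\sum a_kt^k$ be a nonconstant analytic function on an annulus. Let $m$ be the order of $u-a_0$ at $v(t)=s$ and $m'$ the order of $t\,du/dt$ at $v(t)=s'$, where $s,s'$ are irrational. Then $(m'-m)(s'-s)\le v(m)$.
\end{lemma}
\begin{proof}
Add $v(a_m)+ms\le v(a_{m'})+m's$ and $v(m'a_{m'})+m's'\le v(ma_m)+ms'$.
\end{proof}

\subsection{Newton polygons}\label{SS:Newton}
Consider a monic polynomial whose coefficients are analytic on a closed annulus. Let $w_1(s)\le w_2(s)\le\cdots$ be the valuations of its roots at the point $v(t)=s$ of the skeleton. Each $w_i$ is identically $\infty$, or continuous and piecewise affine with rational coefficients. At an irrational $s$, a root of valuation $w_i(s)$ in an extension of degree $a$ has order $a\,w_i'(s)$.

The finite partial sums $w_1+\dots+w_i$ are concave. Indeed, such a sum equals $\min_kv(e_k)/k$, where the $e_k$ are the elementary symmetric functions of the products of $i$ roots, and each $v(e_k)$ is concave in $s$.

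\begin{lemma}\label{L:measure}
Let $\psi$ be continuous, piecewise affine and monotone on an interval of length $\ell$, with $|\psi'|\ge M\ge3$. Let $\Sigma$ be a finite set of reals. If $\dist(\psi(s),\Sigma)\le A\log|\psi'(s)|$ for almost all $s$, then $\ell\le2A\,\#\Sigma\,(1+\log M)/M$.
\end{lemma}
\begin{proof}
The substitution $x=\psi(s)$ gives $\ell\le\sum_{a\in\Sigma}\int_{-\infty}^\infty\min\{1/M,e^{-|x-a|/A}\}\,dx$.
\end{proof}

\section{Logarithmic differentials with clustered poles}\label{S:log}

In this section $X$ is any nice curve over $\C_p$. Fix an integer $n\ge1$ and a rational number $0<\lambda\le1$.

\begin{defn}
A \textbf{cell} is an open subset of $X^{\mathrm{an}}$ with a coordinate $t$ identifying it with the disk $v(t)>0$, or with an annulus $0<v(t)<v(a)$, where $a\in\C_p^\times$ and $v(a)\ge2\lambda$. A disk has one \textbf{end}, with coordinate $t$. An annulus has two, with coordinates $t$ and $a/t$. For $0<s\le\lambda$, the \textbf{$s$-core} of a cell is the set where the coordinate of each end has valuation at least $s$.

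Given pairwise disjoint cells, a divisor $\sum\nu_PP$ is \textbf{balanced} if it is supported in their $\lambda$-cores, has degree $0$ on each cell, and satisfies $\sum\nu_Pv(t(P))=0$ on each annulus.
\end{defn}

\begin{theorem}\label{T:log}
There is an effectively computable $B(n,\lambda)$, independent of $X$ and $p$, with the following property. Let $f_1,f_2\in\C_p(X)^\times$ have linearly independent divisors that are balanced for a family of at most $n$ cells and are together supported on at most $n$ points. Put $\omega_i=df_i/f_i$. Then the rational functions
\[
R=\omega_2/\omega_1,\qquad Q=dR/\omega_1
\]
have degree at most $B(n,\lambda)$.
\end{theorem}

In this section, \textbf{bounded} and $O(1)$ refer to effectively computable functions of $n$ and $\lambda$. An interval is \textbf{long} if the reciprocal of its length is bounded. We index the ends by $j$ and write $\eta_j(s)$ for the point of the skeleton where the coordinate $t$ of the end has valuation $s$. Comparing residues shows that $R$ is nonconstant, so $Q\ne0$.

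Away from the cores, primitives $z,y$ of $\omega_1,\omega_2$ map $X$ to a plane analytic curve of bounded degree, with $R=dy/dz$ and $Q=d^2y/dz^2$. This alone does not bound the number of poles of $R$, because nearly coincident sheets can be joined by many branch points. In that case, however, the sheets must separate very quickly towards some end. We rule this out with an auxiliary polynomial in $R$ and $Q$.

\subsection{Primitives}

\begin{lemma}\label{L:zeros}
Let $0<2s\le\lambda$, and let $\omega\ne0$ be a meromorphic differential with at most $N$ poles in the $s$-core of a cell. Suppose that on the annulus $s<v(t)<2s$ of each end, $\omega=d\phi$ for a meromorphic function $\phi$ taking each value in $\PP^1$ at most $N$ times. Then the number of zeros of $\omega$ in the $2s$-core is effectively bounded in terms of $N$ and $s$.
\end{lemma}
\begin{proof}
At each end choose a subannulus of length $s/(N+1)$ without poles of $\phi$. By (P2), the order there of $\phi$ minus its constant term is at most $N$ in absolute value. Lemma \ref{L:Rolle} gives an irrational $s'\in(s,2s)$ at which $t\omega/dt$ has order at most $N+(2N+2)s^{-1}\log_2N$. Apply (P1) to the part of the cell beyond these radii.
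\end{proof}

\begin{lemma}\label{L:prim}
Let $\omega\ne0$ be a $\C_p$-linear combination of $\omega_1$ and $\omega_2$.
\begin{itemize}
\item[(a)] $\omega$ has an analytic primitive outside the $\lambda$-cores.
\item[(b)] Any such primitive $u$ takes each value $O(1)$ times outside the $3\lambda/4$-cores.
\item[(c)] On the $\lambda/8$-cores, $\omega$ has $O(1)$ zeros and $R$ takes each value $O(1)$ times. On the $\lambda/4$-cores, $Q$ has $O(1)$ zeros and poles.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Write $\dv f_i=\sum\nu_PP$. On each cell, the function $\sum\nu_Pv(t-t(P))$, summed over the $P$ in that cell, vanishes off the $\lambda$-core. Extend it by zero. Its difference from $v(f_i)$ is harmonic on $X^{\mathrm{an}}$, hence constant. After scaling, $v(f_i)=0$ off the cores. As $f_i$ is an open map, it omits the Gauss point there. So it sends each connected component into one residue disk, on which $\log$ is analytic.

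(b) Fix an irrational $s_0\in(3\lambda/4,4\lambda/5)$ and put $s_1=s_0+\lambda/8$. Let $a_j$ be the constant term of $u$ at the end $j$. Let $m_j$ and $\rho_j$ be the order and the valuation of $u-a_j$ at $\eta_j(s_0)$, and put $D_j=\{a:v(a-a_j)>\rho_j\}$. By (P1), outside the $s_0$-cores $u$ takes the value $a$ exactly
\begin{equation}\label{E:count}
-\sum_{j:\,a\in D_j}m_j
\end{equation}
times. It thus suffices to bound the $m_j$ from below.

Suppose that $m_j=-M$ with $M\ge M_0$, where $M_0$ is a large bounded number. By Lemma \ref{L:Rolle}, $t\omega/dt$ has order at most $-M/2-n$ at $\eta_j(s_1)$. It has at most $n$ poles, so its order stays at most $-M/2$ as $v(t)$ increases through the cell. This is impossible in a disk, since $t\omega/dt$ is regular at $t=0$. So the cell is an annulus. At its other end $k$, Lemma \ref{L:Rolle} gives $m_k+8v(m_k)/\lambda\ge M/2$, whence $m_k\ge M/4$. Moreover
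\[
\rho_k\le v(t\omega/dt)\bigl(\eta_k(s_0)\bigr)\le v(t\omega/dt)\bigl(\eta_j(s_1)\bigr)\le\rho_j+v(M)-M\lambda/8<\rho_j.
\]
Choose $a\in D_k$ lying in no smaller disk $D_i$. Since \eqref{E:count} is nonnegative, some $i$ with $D_i\supseteq D_k$ has $m_i\le-M/(8n)$, and $\rho_i\le\rho_k<\rho_j$. There are at most $2n$ ends, so this step cannot be performed $2n$ times in succession. Hence $M\le(8n)^{2n}M_0$.

(c) Apply Lemma \ref{L:zeros} to $\omega$ with $s=\lambda/16$. This also gives the claim for $R$, because $R-a=(\omega_2-a\omega_1)/\omega_1$. Then apply it to $dR$ with $s=\lambda/8$.
\end{proof}

\subsection{Distances between sheets}
Let $z,y$ be primitives of $\omega_1,\omega_2$, and put $\partial=d/dz$. Let $z_j$ be the constant term of $z$ at the end $j$, and let $\rho_j(s)$ be the valuation of $z-z_j$ at $\eta_j(s)$. On $(\lambda/4,\lambda/2)$ the function $\rho_j$ is concave, and its slopes are nonzero bounded integers by Lemma \ref{L:prim}(b) and (P2). So we can choose long closed intervals $I_j\subset(\lambda/4,\lambda/2)$ with rational endpoints such that $\rho_j$ is affine near $I_j$, and such that the intervals $\rho_j(I_j)$ are pairwise disjoint and contain none of the numbers $v(z_i-z_k)$. Let $A_j$ be the annulus $v(t)\in I_j$ of the end $j$. Then $z$ is a finite map from $A_j$ onto an annulus $A_j'$, and the $A_j'$ are pairwise disjoint.

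Let $\sigma=(\sigma_j)$ be a tuple of irrational numbers $\sigma_j\in I_j$. The points $x_j=\eta_j(\sigma_j)$ cut $X^{\mathrm{an}}$ into two compact parts: a part $U$ inside the cells, which contains the $\lambda$-cores, and the remaining part $W$. The points $\zeta_j=z(x_j)$ cut the projective line into at most $2n+1$ closed \textbf{pieces} $V$. No boundary point of $W$ lies over the interior of a piece $V$. So the closure $W_V$ of the part of $W$ over that interior is finite over $V$, of bounded degree, possibly $0$. Let $F_V(Y)\in\mathcal O(V)[Y]$ be the characteristic polynomial of $y$ on $W_V$.

A \textbf{sheet} over a type 3 point $\zeta$ is a point $x$ above $\zeta$ together with an embedding of $\calH(x)$ in an algebraic closure of $\calH(\zeta)$. Over $\zeta_j$, the two adjacent pieces have the same sheets, except that the sheets belonging to $x_j$ occur for only one of them.

The curve $Y_j=A_j\cup(W\cap z^{-1}(A_j'))$ is finite over $A_j'$, of bounded degree. It does not depend on $\sigma$, because the $A_i'$ are disjoint. Fix a sheet at $\eta_j(s)$, and let $\iota$ run through the sheets of $Y_j$ over the same point. The differences $\iota y-y$ are the roots of a monic polynomial with coefficients analytic on $A_j$. Denote their valuations by
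\[
w_{j,1}(s)\le w_{j,2}(s)\le\cdots\qquad(s\in I_j).
\]
The last of them is $\infty$.

\begin{lemma}\label{L:disc}
Let $w\le\infty$, and suppose that every $w_{j,i}$ with $w_{j,i}(\sigma_j)<w$ has bounded slope at $\sigma_j$. For each piece let $0\ne\Delta_V\in\mathcal O(V)$. Suppose that at each boundary point of $V$,
\[
v(\Delta_V)\equiv\sum v(\iota y-\iota'y)\pmod\Q,
\]
where the sum is over the ordered pairs of sheets of $W_V$ with $v(\iota y-\iota'y)<w$. Then the $\Delta_V$ have $O(1)$ zeros in total.
\end{lemma}
\begin{proof}
Add the formulas (P1) for all pieces. At $\zeta_j$, a pair involving no sheet of $x_j$ occurs for both adjacent pieces, with opposite orientations, and cancels. Each remaining pair has valuation $w_{j,i}(\sigma_j)<w$ for some $i$, so it contributes $O(1)$.
\end{proof}

\begin{prop}\label{P:key}
Suppose that for each $j$ the functions $w_{j,1},\dots,w_{j,i_j}$ are finite and have bounded slopes on $I_j$, where $i_j\ge0$. Put $\psi_j=w_{j,i_j+1}$, and let each $\sigma_j$ lie in the middle third of $I_j$. If $\psi_0=\min_i\psi_i(\sigma_i)$ is finite and is attained at the end $j$, then $\psi_j'(\sigma_j)=O(1)$.
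\end{prop}

\begin{proof}[Proof of Theorem \ref{T:log}, assuming Proposition \ref{P:key}]
Start with all $i_j=0$. If some $\psi_j$ is finite, apply the proposition to $2n+1$ tuples $\sigma$ whose $j$-th coordinates, for each $j$, are separated by long intervals. For two of the tuples the minimum is attained at the same $j$. The function $w_{j,1}+\dots+w_{j,i_j}+\psi_j$ is concave, so $\psi_j$ has bounded slopes between the two values of $\sigma_j$. Shrink $I_j$ to a long interval between them and increase $i_j$ by one.

The degrees of the $Y_j$ were bounded at the outset, so this process stops after a bounded number of steps. At that point every finite $w_{j,i}$ has bounded slopes. Apply Lemma \ref{L:disc} with $w=\infty$ and with $\Delta_V$ the product of the nonzero differences of roots of $F_V$. This $\Delta_V$ is divisible by the discriminant of the squarefree part of $F_V$. Implicit differentiation shows that $\Delta_VR$ and $\Delta_V^3Q$ are analytic on $W_V$. So $R$ and $Q$ have $O(1)$ poles on $W$. They have $O(1)$ poles on $U$ by Lemma \ref{L:prim}(c).
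\end{proof}

\subsection{Proof of Proposition \ref{P:key}}
Multiplying $z$ and $y$ by constants changes no slope. By Lemma \ref{L:prim}, the valuations of $z-z_j$ and of $Q$ at $\eta_j(s)$ vary by $O(1)$ for $s\in I_j$. For $Q$, note that $R$ minus its constant term has nonzero bounded order by (P2), and use \eqref{E:der}. We may therefore assume that
\begin{equation}\label{E:norm}
v(z-z_j)=O(1),\qquad v(Q)=O(1)\qquad\text{at $\eta_j(s)$ for all }s\in I_j.
\end{equation}

\subsubsection{A nearby curve with few branch points}
Let $N$ bound the degrees of the $W_V$. Choose a rational $w<\psi_0$, with $\psi_0-w=O(1)$, at distance more than $2N$ from all the numbers $v(\iota y-\iota'y)$, where $\iota,\iota'$ are sheets of $W$ over some $\zeta_i$. Choose $\epsilon,\gamma\in\C_p$ with $v(\epsilon)=w$ and $v(\gamma)=v(\gamma-1)=0$. Define the monic polynomials
\[
F_V^*(Y)=\frac{\gamma F_V(Y)-F_V(Y+\epsilon)}{\gamma-1}.
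\]
They have the following property:
\begin{equation}\label{E:ball}
\text{\parbox{0.8\textwidth}{over any point of $V$, each ball $v(Y-Y_0)\ge w$ contains equally many roots of $F_V$ and of $F_V^*$.}}
\end{equation}
Indeed, if the ball contains $e$ roots of $F_V$, then $F_V(Y_0+\epsilon T)$ is a constant multiple of an integral polynomial $f(T)$ whose reduction is monic of degree $e$. The reduction of $\gamma f(T)-f(T+1)$ then also has degree $e$.

Over $\zeta_i$, with $Y_0$ a root of $F_V$, the choice of $w$ lets us take $f(T)\equiv T^e$ modulo terms of valuation greater than $2N$. The roots of $\gamma T^e-(T+1)^e$ are the units $1/(\theta-1)$ with $\theta^e=\gamma$. Their differences have rational valuation at most $1$. By Hensel's lemma, two roots of $F_V^*$ in the same ball are distinct, and their difference has rational valuation. For roots in different balls, the valuation of the difference depends only on the balls. So Lemma \ref{L:disc} applies to the discriminants of the $F_V^*$, and these have $O(1)$ zeros.

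Let $W^*$ be the disjoint union of the normalizations of the curves $F_V^*=0$. On $W^*$ we write $y$ for the root of $F_V^*$, and again put $R=\partial y$ and $Q=\partial^2y$. By implicit differentiation, $R$ and $Q$ have $O(1)$ poles on $W^*$, and hence on $W^*\sqcup U$.

\subsubsection{The auxiliary polynomial}
We first choose a meromorphic function $\phi$ on $W^*\sqcup U$, with $O(1)$ poles, whose valuation over $z(\eta_i(s))$ on $W^*$, and at $\eta_i(s)$ on $U$, is $-\rho_i(s)$ for $s\in I_i$. On $W^*$ take $\sum_i\gamma_i/(z-z_i)$, where the $\gamma_i$ are units all of whose nonempty subsums are units. On a disk of $U$ take a monomial in $t$. On an annulus of $U$, \eqref{E:der} gives $\rho_i(s)=v(t\,dz/dt)+O(1)$ at both ends. By Lemma \ref{L:prim}(c), the function $v(t\,dz/dt)$ has bounded slopes between them. The two prescribed affine functions thus extend to a piecewise affine function with $O(1)$ rational breakpoints and bounded integer slopes. This is the valuation of a rational function of $t$ of bounded degree, which we take as $\phi$.

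Let $\Pi\ne0$ be a polynomial in two variables over $\C_p$, of degree at most $b$. Write
\[
\Pi(R+S,Q+T)=\sum h_{kl}S^kT^l,\qquad h=h_{00}.
\]
For a point $x$ of $Y_i$ or of $W^*$ over $z(\eta_i(s))$, and for real $\beta$, put
\[
\Theta(x,\beta)=\min_{k,l}\bigl\{v(h_{kl})(x)+k(\beta-\rho_i(s))+l(\beta-2\rho_i(s))\bigr\}.
\]
This is the Gauss valuation of $\Pi$ on a bidisk centred at $(R,Q)$. If two sheets over the same type 3 point satisfy $v(\iota y-\iota'y)\ge w$, then by \eqref{E:der}
\[
v(\iota R-\iota'R)\ge w-\rho_i(s)-O(1),\qquad v(\iota Q-\iota'Q)\ge w-2\rho_i(s)-O(1).
\]
So there is a rational $\beta_0=\psi_0-O(1)$, independent of $\Pi$, such that for $\beta\le\beta_0$ the two bidisks coincide. That is,
\begin{equation}\label{E:same}
v(\iota y-\iota'y)\ge w\quad\Longrightarrow\quad\Theta(\iota,\beta)=\Theta(\iota',\beta)\quad\text{for }\beta\le\beta_0.
\end{equation}

\begin{lemma}\label{L:box}
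There is a bounded $B_1$, independent of $b$, with the following property. Let $\beta\le\beta_0$ be rational, and let $x$ be a type 3 point of $W^*$ or $U$ at which $\Theta$ is defined. Then $\Theta(x,\beta)$ is the valuation of an element of $\calH(x)$ whose order is at most $bB_1$ in absolute value. Consequently $\Theta(\cdot,\beta)$ has slopes $O(b)$ along every lift to $Y_i$ of the skeleton of $A_i'$.
\end{lemma}
\begin{proof}
On $W^*\sqcup U$ consider $H=\Pi(R+a_1\phi,Q+a_2\phi^2)$, where $a_1,a_2\in\C_p$ have valuation $\beta$. It has at most $bB_1$ poles, with $B_1$ bounded. For $a_1,a_2$ with generic residues, $v(H)=\Theta(\cdot,\beta)$ at $x$ and at all boundary points. Let $a\in\C_p$ have valuation different from these finitely many values. Then $v(H-a)=\min\{\Theta(\cdot,\beta),v(a)\}$ at the boundary points.

Apply (P1) to $H-a$. By \eqref{E:ball} and \eqref{E:same}, the boundary terms of $W^*$ can be computed with the sheets of the $W_V$ instead. All of them then cancel between adjacent pieces, except those of the points $x_i$. These cancel against the boundary terms of $U$. So $H$ takes the value $a$ at most $bB_1$ times, and (P2) bounds its order at $x$.

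The last assertion follows at points of $U$ directly, and at points of $W$ from \eqref{E:ball} and \eqref{E:same}.
\end{proof}

Fix a bounded $b$ with $\binom{b+2}2>2bB_1+1$. By linear algebra we can choose $\Pi\ne0$ so that the Laurent coefficients of $h\in\calH(x_j)$ vanish in all degrees between $-bB_1$ and $bB_1$. By Lemma \ref{L:box}, the term $k=l=0$ does not attain the minimum defining $\Theta(x_j,\beta_0)$. Therefore the concave function
\[
\Theta_0(\beta):=\Theta(x_j,\beta)
\]
has slopes at least $1$ for $\beta\le\beta_0$. It has at most $b$ breakpoints.

\subsubsection{Sheets cannot separate quickly}
Write $\psi=\psi_j$. It differs from a concave function by a function with bounded slopes. We may assume that $|\psi'(\sigma_j)|$ exceeds any given bounded number. Then there is a long interval $I\subset I_j$, with endpoint $\sigma_j$, on which $\psi$ decreases away from $\sigma_j$ and $|\psi'|\ge M:=|\psi'(\sigma_j)|-O(1)$.

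Let $\Sigma$ consist of $0$, $\psi_0$, the breakpoints of $\Theta_0$, and $w_{j,i_j}(\sigma_j)$ if $i_j>0$. We claim that for a suitable bounded $A$,
\begin{equation}\label{E:claim}
\dist(\psi(s),\Sigma)\le A\log|\psi'(s)|\qquad\text{for all irrational }s\in I.
\end{equation}
By Lemma \ref{L:measure} this bounds $M$ and proves the proposition.

Suppose that \eqref{E:claim} fails at $s$. The implied constants below do not depend on $A$, which we take large in comparison with them. Choose a sheet $\iota$ for which $\delta=\iota y-y$ has valuation $\psi(s)$. We work in an extension $L$ of $\calH(\eta_j(s))$, of bounded degree, that contains the image of $\iota$. The order of $\delta$ is a bounded positive integer times $\psi'(s)$. By \eqref{E:der} and \eqref{E:norm}, $v(\partial G)\ge v(G)-O(1)$ for all $G\in L$.

\emph{Step 1: $\delta$ is small.} Let $a$ and $a'$ be the constant terms of $R$ and of $y-az$ in $\calH(\eta_j(s))$, and put $u=y-az-a'$. By Lemma \ref{L:prim} and (P2), $R-a$ and $u$ have nonzero bounded orders, and $\iota u$ has bounded order. By \eqref{E:der} and \eqref{E:norm} we get $v(R-a)=O(1)$, and then $v(u)=O(1)$. The order of $\delta=\iota u-u$ differs from those of $u$ and $\iota u$, so $v(\delta)>v(u)$. As $0\in\Sigma$, it follows that $\psi(s)>A\log|\psi'(s)|$.

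\emph{Step 2: comparison at equal values of $R$.} For $\kappa\in L$ whose valuation exceeds a suitable bounded number, $\tau(G)=\sum_k\kappa^k\partial^kG/k!$ defines a valuation-preserving $\C_p$-algebra endomorphism of $L$. By Step 1 and Hensel's lemma, we can choose $\kappa$ so that $\tau(R)=\iota R=R+\partial\delta$. Modulo terms of valuation at least $2\psi(s)-O(1)$, we then have $\kappa\equiv\partial\delta/Q$ and
\[
\Delta:=\iota Q-\tau(Q)\equiv\partial^2\delta-\frac{\partial Q}{Q}\,\partial\delta=Q^2\,\frac{d^2\delta}{dR^2}.
\]
Lemma \ref{L:second}, with $\xi=R-a$, bounds the valuation of the right side from above, and \eqref{E:der} bounds it from below. Hence
\begin{equation}\label{E:Delta}
v(\Delta)=\psi(s)+O(\log|\psi'(s)|).
\end{equation}
In particular $0<v(\Delta)<\beta_0$, and $v(\Delta)$ is at distance at least $A-O(1)$ from $0$, from $\beta_0$, and from the breakpoints of $\Theta_0$. By Taylor's formula,
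\begin{equation}\label{E:Taylor}
\iota h=\Pi\bigl(\tau(R),\tau(Q)+\Delta\bigr)=\sum_l\tau(h_{0l})\Delta^l.
\end{equation}

\emph{Step 3: an upper bound for $v(\iota h)$.} The identity
\[
\partial h_{kl}=(k+1)Q\,h_{k+1,l}+(l+1)\,\partial Q\,h_{k,l+1}
\]
gives, by induction on $k$, that $v(h_{kl})\ge\min_{m\le k+l}v(h_{0m})-O(1)$ at $\eta_j(s)$. Put $\vartheta(\beta)=\min_l\{v(h_{0l})+l\beta\}$ at this point. For $0\le\beta\le\beta_0$ we obtain
\[
\vartheta(\beta)=\Theta(\eta_j(s),\beta)+O(1)=\Theta_0(\beta)+O(1),
\]
using Lemma \ref{L:box} for the second equality. Thus $\vartheta$ is within $O(1)$ of an affine function on an interval of radius $A-O(1)$ around $v(\Delta)$. Since $\vartheta$ is concave with integer slopes, $v(\Delta)$ is not one of its breakpoints. So a single term dominates in \eqref{E:Taylor}. As $\Theta_0$ has slopes at least $1$,
\begin{equation}\label{E:upper}
v(\iota h)=\vartheta(v(\Delta))=\Theta_0(v(\Delta))+O(1)\le\Theta_0(\beta_0)-A+O(1).
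\end{equation}

\emph{Step 4: a lower bound for $v(\iota h)$.} Suppose that $i_j>0$. The function $w_{j,i_j}\le\psi$ varies by $O(1)$ on $I$, and $\psi(s)$ is far from $w_{j,i_j}(\sigma_j)$. Since $\psi\ge\psi(s)$ between $s$ and $\sigma_j$, we get $\psi>w_{j,i_j}$ on that whole segment.

Lift the segment to the finite cover $A_j\times_{A_j'}Y_j$ of $A_j$, starting from our pair of sheets. Along the lift, $v(\iota y-y)$ is continuous and always equals one of the $w_{j,i}$. It cannot cross the gap between $w_{j,i_j}$ and $\psi$, so it stays at least $\psi$; this is also clear when $i_j=0$. The lift therefore ends at a sheet $\iota_0$ over $\zeta_j$ with $v(\iota_0y-y)\ge\psi_0>w$. By Lemma \ref{L:box} and \eqref{E:same},
\[
v(\iota h)\ge\Theta(\iota,\beta_0)=\Theta(\iota_0,\beta_0)+O(1)=\Theta_0(\beta_0)+O(1).
\]
For large $A$ this contradicts \eqref{E:upper}. So \eqref{E:claim} holds, and Proposition \ref{P:key} is proved. \qed

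\section{Chabauty on $\Sym^dX$ in bounded genus}\label{S:Chab}

We return to curves over $K$. The proof of the next result adapts Khovanskii's use of Rolle's theorem \cite{Kho}: the integrals are replaced one at a time by their derivatives, which are algebraic.

\begin{prop}\label{P:Kho}
If $X$ has good reduction at $\mathfrak p$, each residue disk of $\Sym^dX$ contains at most $(2g)^{c_1}$ $\mathfrak p$-isolated $K$-points, where $c_1=c_1(d,[K:\Q])$ is effectively computable.
\end{prop}
\begin{proof}
Pull the residue disk back to a product of $d$ residue disks of $X$. By Riemann--Roch on the smooth model, these have coordinates $t_1,\dots,t_d$ that are rational functions of degree at most $2g+1$, defined over an unramified extension of $K_{\mathfrak p}$. For rational $0<s\le1$ let $\mathbb B_s$ be the polydisk $v(t_i)\ge s$. The $K$-points lift to $\mathbb B_s$ for $s=1/(d[K:\Q])$.

An \emph{integral} will mean a function $\sum_i\int^{P_i}\omega$ with $\omega$ regular. For $\delta\ge2g+1$, a rational function on $X^d$ has \emph{complexity at most $\delta$} if it is a quotient of sections of $\mathcal L^{\boxtimes d}$ with $\deg\mathcal L\le\delta$. Arithmetic operations and the derivations $\partial/\partial t_i$ increase complexity by at most a constant factor. The partial derivatives of an integral are rational functions of complexity $O(g)$.

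Consider systems $F_1=a_1,\dots,F_d=a_d$, where at most $j$ of the $F_i$ are integrals and the others are rational of complexity at most $\delta$. Call a solution \emph{simple} if the $F_i$ are regular there and have independent differentials. Let $M(j,\delta,s)$ be the supremum of the number of simple solutions in $\mathbb B_s$. Simple solutions persist under small changes of the $a_i$, so we may assume that no denominator vanishes at them. By B\'ezout's theorem, $M(0,\delta,s)=O_d(\delta^d)$.

Finitely many isolated zeros of the annihilating integrals remain isolated zeros of $d$ generic linear combinations. A small generic change of the constants then gives at least as many simple solutions. So it suffices to show that
\begin{equation}\label{E:ind}
M(j,\delta,s)\le(2M_1/s)^{O(1)},\qquad M_1:=M(j-1,O_d(\delta),s/2),
\end{equation}
with an absolute exponent.

Take a system with $F_d$ an integral, and $M$ of its simple solutions in $\mathbb B_s$. Let $Z$ be the normalization of the union of the irreducible components through these solutions of $\{F_1=a_1,\dots,F_{d-1}=a_{d-1}\}\subset\mathbb B_{s/2}$, with denominators cleared. It is an affinoid curve. By Noether normalization, a linear form $t$ in the $t_i$ with generic unit coefficients is a finite map from $Z$ to the disk $v(t)\ge s/2$. A general fibre consists of simple solutions of the system with $F_d$ replaced by $t$. So the degree $N$ of this map is at most $M_1$.

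The function $G=dF_d/dt$ on $Z$ is a quotient of two Jacobian determinants, so it is the restriction of a rational function of complexity $O_d(\delta)$. It vanishes identically on no component. As for $t$, its general fibres have at most $M_1$ points. By (P2), its order at every type 3 point is at most $M_1$ in absolute value. Hence its valuations over the points $s/2\le v(t)\le s$ of the skeleton lie within $M_1$ of a set $\Sigma$ of at most $N$ numbers.

Let $w_1\le\dots\le w_N$ be the valuations of the roots of the characteristic polynomial of $F_d-a_d$, as functions on $[s/2,s]$, and put $S_i=w_1+\dots+w_i$. The norm of $F_d-a_d$ has at least $M$ zeros with $v(t)\ge s$, so $S_N'\ge M$. Put $s_i=s/2+is/(2N)$. Let $i\ge1$ be minimal such that the left slope of $S_i$ at $s_i$ is at least $iM/N$. By concavity of $S_i$ and $S_{i-1}$, we have $w_i'\ge M/N$ on $[s_{i-1},s_i]$. We may assume that $M/N\ge3$. At each irrational point of this interval, \eqref{E:der} shows that $w_i$ is within $O(\log(Nw_i'))$ of a valuation of $G$. Lemma \ref{L:measure}, with $\ell=s/(2N)$ and $A=O(M_1)$, now gives \eqref{E:ind}.
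\end{proof}

\section{Computation of the upper bound}\label{S:count}

In this section divisors are $K$-rational, and $O(1)$ denotes an effectively computable function of $d$, $r$ and $[K:\Q]$.

\subsection{The quotient curve}
We use one of two families of pairwise disjoint cells.
\begin{itemize}
\item[(A)] Let $\mathfrak p\mid3$, and let $k$ be the compositum of the extensions of $K_{\mathfrak p}$ of degree at most $d$. By \cite[Proposition 5.3]{Sto19}, $X(k)$ is covered by at most $c_0g$ open disks and annuli over $k$, where $c_0$ depends effectively on the size of the residue field of $k$. They are distinct formal fibres of a model, hence disjoint. We discard those without $k$-points.
\item[(B)] Let $\mathfrak p$ be any prime of good reduction, and take the residue disks of $X$, with coordinates defined over unramified extensions of $K_{\mathfrak p}$.
\end{itemize}
There is an effective $\lambda$, depending only on $d$ and $[K:\Q]$, such that in both cases all points of degree at most $d$ over $K$ lie in the $\lambda$-cores. Put $n=d(2d+4)(r+2)$ and $B=\max\{2,B(n,\lambda)\}$.

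Let $\calK\subseteq K(X)$ be the subfield generated over $K$ by all functions of degree at most $B$. Suppose that $\calK\ne K$. Then $\calK$ corresponds to a morphism of nice curves
\[
\pi\colon X\to X',\qquad\deg\pi\le B.
\]
The field $\calK$ is generated by one nonconstant function of degree at most $B$ and at most $\log_2B$ further such functions. It is therefore generated by the first function and one linear combination of the others, and Riemann's inequality gives $g(X')\le B^3$. The Jacobian of $X'$ has rank at most $r$.

A \textbf{fibre} is a divisor $\pi^*D'$ with $D'$ a closed point of $X'$. A \textbf{$\Q$-pullback} is the pullback of a divisor with rational coefficients. If $\calK=K$, we agree that there are no fibres and no ramification points, that $0$ is the only $\Q$-pullback, and that the ``image'' of a divisor is its support.

\begin{lemma}\label{L:rel}
Let $\nu_1,\dots,\nu_{r+2}$ be linearly independent balanced divisors, together supported on at most $n$ geometric points. The principal divisors in their $\Z$-span form a lattice of rank at least $2$, and $\calK\ne K$. If $\dv f$ lies in this lattice, then $df/f$ is pulled back from $X'$, and $\dv f$ is a $\Q$-pullback.
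\end{lemma}
\begin{proof}
The first assertion holds because $J(K)$ has rank $r$. Given a nonzero element $\dv f$ of the lattice, choose an independent one, $\dv f_2$. Theorem \ref{T:log}, with $f_1=f$, shows that $R,Q\in\calK$. So $\calK\ne K$, and $df/f=dR/Q$ comes from $X'$. Taking residues gives the last claim.
\end{proof}

\begin{lemma}\label{L:her}
Nonzero subdivisors of a nonspecial divisor are nonspecial. If a fibre $\pi^*D'$ is nonspecial, then so is $D'$, and $g(X')\ge2$. The property of being $\mathfrak p$-isolated also passes to subdivisors and from $\pi^*D'$ to $D'$. The number of nonspecial fibres of degree at most $d$ is bounded in terms of $d$, $r$ and $[K:\Q]$.
\end{lemma}
\begin{proof}
Adding a fixed divisor, and applying $\pi^*$, are finite injective morphisms of symmetric powers. They carry special sets into special sets and Chabauty loci into Chabauty loci. Every point of a symmetric power of a curve of genus at most $1$ is special. This proves all but the last assertion.

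A nonspecial $D'$ of degree $j$ has $h^0(D')=1$. The map from $\Sym^jX'$ to its image $W_j\subseteq\operatorname{Pic}^jX'$ is an isomorphism over the open set $h^0=1$. So the class of $D'$ determines $D'$, and it lies on no positive-dimensional coset contained in $W_j$. Since $g(X')\le B^3$, Theorem \ref{T:GGK} applied to a translate of $W_j$ gives the bound.
\end{proof}

\subsection{Divisors that contain no fibre}
Give each geometric point of degree at most $d$ a \textbf{label}: the point itself if $\pi$ ramifies there, and its cell otherwise. The \textbf{type} of an effective divisor of degree at most $d$ is the multiset of the labels of its geometric points.

\begin{prop}\label{P:type}
There is a set $\calE$ of $O(1)$ closed points with the following property. Among the effective divisors of degree at most $d$ that avoid $\calE$ and contain no fibre, at most $d!\,(2d+3)^d$ have any given type.
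\end{prop}
\begin{proof}
Call a family of $2d+4$ nonzero effective divisors of degree at most $d$ a \emph{bouquet} if they have disjoint supports, have the same type, and contain no fibre. Its members contain no ramification point, since they would all share it.

We claim that the span of a bouquet contains a balanced divisor that is not a $\Q$-pullback. Being balanced imposes at most $d+1$ rational linear conditions: the coefficients must sum to zero, and there is one condition for each annulus. So the balanced combinations form a space of dimension at least $d+3$. Now join two members if their images in $X'$ meet. In a $\Q$-pullback, the coefficient of a member determines those of its neighbours. A member without neighbours has coefficient $0$, for otherwise its support would be a union of unramified fibres. So the $\Q$-pullbacks in the span form a space of dimension at most $d+2$. This proves the claim.

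Suppose that $r+2$ bouquets had pairwise disjoint images, and choose such a divisor $\nu_i$ for each. By Lemma \ref{L:rel}, a nonzero combination of the $\nu_i$ is a $\Q$-pullback. By disjointness so is one of the $\nu_i$, a contradiction. Thus a maximal family of bouquets with disjoint images has at most $r+1$ members. Let $\calE$ be the set of closed points above their images. Every bouquet meets $\calE$.

Encode an effective divisor $\sum m_PP$, where the $P$ are closed points, as the set of pairs $(P,i)$ with $1\le i\le m_P$. By the sunflower lemma \cite{ER}, a family of more than $d!\,(2d+3)^d$ sets of size at most $d$ contains $2d+4$ sets whose pairwise intersections all coincide. If the proposition failed, subtracting this common part would give a bouquet avoiding $\calE$.
\end{proof}

\begin{prop}\label{P:inj}
In case \textup{(B)}, suppose that $\calK=K$ or $p>B$. There is a set $\calE'$ of $O(1)$ closed points such that reduction modulo $\mathfrak p$ is injective on the effective divisors of degree at most $d$ that avoid $\calE'$ and contain no fibre. If $\calK=K$, one can take $\#\calE'\le r+1$.
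\end{prop}
\begin{proof}
Consider the differences $\nu=E-E'\neq0$, where $E$ and $E'$ are effective of degree at most $d$, have disjoint supports, contain no fibre, and have the same reduction. They are balanced. It suffices to find a set $\calE'$ meeting all of them. If $\calK=K$, they span a space of dimension at most $r+1$ by Lemma \ref{L:rel}. An element of this space is determined by its coefficients at a suitable set of at most $r+1$ closed points, which we take as $\calE'$.

Now let $\calK\ne K$ and $p>B$. For each $\nu$, the integers $m$ such that $m\nu$ is the pullback of an integral divisor form an ideal. It is proper, because $E$ contains no fibre, and it is either zero or contains $B!$. So it lies in $\ell\Z$ for some prime $\ell=\ell(\nu)\le B$. We claim that there are no $\nu_1,\dots,\nu_{r+2}$ with disjoint images and the same $\ell$. Granting this, a maximal family of differences with disjoint images has at most $B(r+1)$ members, and we let $\calE'$ consist of the points above their images.

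Suppose that such $\nu_i$ exist. By Lemma \ref{L:rel}, there is a relation $\sum m_i\nu_i=\dv f$ that is primitive in the lattice of relations. The classes of the $\nu_i$ lie in the kernel of reduction, which has no $\ell$-torsion since $\ell\ne p$. So not all $m_i$ are divisible by $\ell$. If $f\in\calK$, then each $m_i\nu_i$ is the pullback of an integral divisor, which gives the desired contradiction.

It remains to show that $f\in\calK$. As $df/f$ comes from $X'$, the function $f^{\deg\pi}$ is a constant multiple of the norm of $f$, so it lies in $\calK$. Suppose that $f\notin\calK$, and let $X''$ be the curve with function field $\calK(f)$. The map $X\to X''$ has degree at most $B/2$.

If $X''$ has genus $0$, its function field is generated by functions of degree at most $2$. These have degree at most $B$ on $X$, so they lie in $\calK$, a contradiction.

If $X''$ has genus at least $1$, then it has a smooth model, and $X\to X''$ extends to a finite morphism of smooth models \cite[Corollary 4.10]{LL}. Since $\dv f$ reduces to $0$, we can scale $f$ to have reduction $1$. Over a finite extension, the Kummer cover $X''\to X'$ has an automorphism $f\mapsto\zeta f$, where $\zeta\ne1$ has order at most $B$. It extends to the smooth model, so $\zeta$ reduces to $1$. This is impossible, since $p>B$.
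\end{proof}

\subsection{Proofs of the main theorems}
Given a finite set $\calE$ of closed points, every nonspecial divisor $E$ of degree $d$ can be written as
\begin{equation}\label{E:split}
E=E_1+E_2,
\end{equation}
where $E_1$ is a sum of fibres and of points of $\calE$, while $E_2$ is effective, avoids $\calE$ and contains no fibre. The fibres that occur are nonspecial. If $\#\calE=O(1)$, then by Lemma \ref{L:her} the number of possible $E_1$ is at most a constant $C_0=C_0(d,r,[K:\Q])$.

\begin{proof}[Proof of Theorem \ref{T:main}]
(a) Use the cells (A) and the set $\calE$ of Proposition \ref{P:type}. By Riemann--Hurwitz, there are at most $\Lambda=(c_0+2)g+2B$ labels. So there are at most $d!\,(2d+3)^d\Lambda^j$ choices for $E_2$ of degree $j$. If $E_2$ has degree $d$, then $E_1=0$. The number of nonspecial points is therefore at most
\[
d!\,(2d+3)^d\bigl(\Lambda^d+d\,C_0\Lambda^{d-1}\bigr).
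\]
This gives the bound with $c=d!\,(2d+3)^d(c_0+2)^d$.

(b) Use the cells (B). If $\calK\ne K$, choose a nonconstant $\phi\in\calK$ of degree at most $B$ on $X$. Every ramification point of $\pi$ is a pole of $\phi$ or a zero of $d\phi$. By Lemma \ref{L:zeros} with $s=\lambda/2$, each $\lambda$-core contains $O(1)$ such points. For $E$ in a given residue disk there are thus $O(1)$ possible types for $E_2$, and by Proposition \ref{P:type} there are $O(1)$ possible $E_2$. So the disk contains at most $O(1)\,C_0$ nonspecial points.

If $\calK=K$ or $p>B$, use \eqref{E:split} with the set $\calE'$ of Proposition \ref{P:inj}. There are at most $N_j$ choices for $E_2$ of degree $j$, so the total is at most $N_d+C_0(N_0+\dots+N_{d-1})$.

Otherwise $q\le B^{[K:\Q]}$, and by semicontinuity the reduction of $X$ has a nonconstant function of degree at most $B$ over $\F_q$. It then has at most $B(q^i+1)\le(B(q+1))^i$ points over $\F_{q^i}$. Comparing zeta functions gives $N_d\le(B(q+1))^d=O(1)$. The bound for each disk now bounds the total by a constant, and we conclude because $N_0=1$.
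\end{proof}

\begin{proof}[Proof of Theorem \ref{T:eff}]
(a) The bound $(2g)^{c_1}$ is Proposition \ref{P:Kho}. For the other bound, we saw above that a residue disk allows $O(1)$ choices of $E_2$. It remains to count the fibres $\pi^*D'$ that can occur in $E_1$. If there is one, then $g(X')\ge2$ and $D'$ is $\mathfrak p$-isolated, by Lemma \ref{L:her}. By \cite[Corollary 4.10]{LL}, $X'$ has good reduction and $\pi$ extends to a finite morphism of smooth models. The reduction of $\pi^*D'$ is one of at most $2^d$ subdivisors of the reduction of $E$, and it determines the reduction of $D'$. Proposition \ref{P:Kho} for $X'$, whose genus is at most $B^3$, leaves $O(1)$ choices.

(b) Take $C_1\ge B^3$. Then $\calK=K$ or $g(X')\le1$. So there are no nonspecial fibres, and $C_0=O(1)$.

(c) Here $\calK=K$, so there are no fibres and \eqref{E:split} applies to every effective divisor. Use the set $\calE'$ of Proposition \ref{P:inj}, which has at most $r+1$ elements. There are at most $\binom{r+j}{j}$ sums $E_1$ of $j$ of these points. For each of them, $E_2$ has a fixed degree at most $d-j$ and is determined by its reduction. The sequence $(N_i)$ is nondecreasing because $X(K)\ne\emptyset$, so there are at most $N_{d-j}$ choices for $E_2$.
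\end{proof}

\begin{remark}
\normalfont
The rank enters only through Lemmas \ref{L:rel} and \ref{L:her}. So Theorem \ref{T:main} holds, with the same proof, for the divisors made up of closed points from any set that generates a subgroup of $\operatorname{Pic}X$ whose degree $0$ part has rank $r$. In this form the exponent $d$ in (a) is optimal. Take a hyperelliptic curve over $\Q$ of genus $g>d$ with all Weierstrass points rational and geometrically simple Jacobian; such curves exist by specialization \cite{Mas}. The Weierstrass points give $r=0$, and the $\binom{2g+2}{d}$ sums of $d$ distinct ones are nonspecial, by the description of the special set in \S\ref{S:app}. We do not know whether the order $g^d$ is attained with the rank of all of $J(K)$ bounded.
\end{remark}

\section{An application}\label{S:app}

Suppose that $X$ has good reduction at $\mathfrak p$ and $K$-gonality at most $\gamma$. As in the proof of Theorem \ref{T:main}(b), we have $N_d\le(\gamma(q+1))^d$. So, whatever the genus, $(\Sym^dX)(K)$ has at most
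\begin{equation}\label{E:gon}
C(d,r,[K:\Q])\,\bigl(\gamma(q+1)\bigr)^d
\end{equation}
nonspecial points.

\begin{proof}[Proof of Corollary \ref{C:hyp}]
Consider the curves $y^2=f(x)$ in the family for which $f$ is squarefree modulo $3$. They have good reduction at $3$ and form a congruence family of positive density. By the theorem of Bhargava and Gross \cite{BG}, at least a quarter of them have $r\le1$. All but a set of density zero have geometrically simple Jacobian. See \cite[\S2]{GM} for both statements.

Let $X$ be a curve with these properties. Every rational map from a group variety to $J$ is a translate of a homomorphism. Since $d<g$ and $J$ is geometrically simple, such a map is constant if it factors through $\Sym^dX$. So the special set of $\Sym^dX$ is the locus $h^0\ge2$. As $d<g$, a divisor in this locus contains a fibre of the hyperelliptic map. If the divisor is a closed point, it is then pulled back from a point of degree $d/2$ on $\PP^1$.

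The points to be counted therefore give nonspecial points of $(\Sym^dX)(\Q)$, each accounting for $d$ conjugates. By \eqref{E:gon} with $\gamma=2$ and $q=3$, we can take $B_d=8^d\,d\,\max_{r\le1}C(d,r,1)$.
\end{proof}

\end{document}
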